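\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\S}{\mathbb S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Stochastic Sea of a Typical Trace Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical trace map has positive metric entropy on any prescribed compact level $V\in(-1,0)$ of the Fricke--Vogt invariant, and we compute the entropy to leading order. Take the trace map defined by the first $2n$ partial quotients of a random number. With probability tending to one, its Lyapunov exponent equals $\frac2\pi\arccos\sqrt{-V}+o(1)$ times the logarithm of its dilatation, outside a set of area $o(1)$. The map is a single polynomial diffeomorphism, iterated without noise.
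\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the family of \emph{trace maps}
\[
T_a=\iota\circ\tau^a\quad(a\ge1),\qquad \tau(x,y,z)=(2xy-z,y,x),\quad \iota(x,y,z)=(x,z,y).
\]
The first of them is the Fibonacci trace map. If $x,y,z$ are the half-traces of matrices $BA,A,B$, then $T_a$ is induced by $(A,B)\mapsto(BA^a,A)$. These maps preserve the surfaces
\[
x^2+y^2+z^2-2xyz-1=V.
\]
For $V\in(-1,0)$ such a surface has a compact component $\S_V$. It is an analytic sphere, it is a relative $\mathrm{SU}(2)$ character variety of the punctured torus, and it carries an invariant analytic area $m$ of total mass one.

For an irrational $\alpha=[a_1,a_2,\dots]\in(0,1)$ with convergents $p_k/q_k$, put
\[
T_{\alpha,n}=T_{a_{2n}}\circ\dots\circ T_{a_1}.
\]
This map renormalizes the Sturmian sequences whose frequency has period $a_1,\dots,a_{2n}$. It is also the action of a pseudo-Anosov mapping class with dilatation comparable to $q_{2n}$.

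For the Fibonacci map and $V$ near zero, Yessen \cite{Ye} found the conservative Newhouse phenomena, which Duarte \cite{Du} and Gorodetski \cite{Gor} had established for the standard map. He asked whether the \emph{stochastic sea}, the set of points with positive Lyapunov exponent, has positive area. He also recorded a question of Franks on the density of periodic points. We address both questions for typical trace maps, on every level.

\subsection{Statement of the main result (Theorem \ref{t:main})}
Set
\[
\ell(V)=\frac2\pi\arccos\sqrt{-V}\in(0,1).
\]
Let $\chi_{\alpha,n}(p)$ be the upper Lyapunov exponent of $T_{\alpha,n}|_{\S_V}$ at $p$.

\begin{thm}\label{t:main}
Let $V\in(-1,0)$ and $\eps>0$. The Lebesgue measure of the set of $\alpha\in(0,1)$ with the following properties tends to one as $n\to\infty$.
\begin{enumerate}
\item $\int|\chi_{\alpha,n}/\log q_{2n}-\ell(V)|\,dm<\eps$.
\item The metric entropy satisfies $|h_m(T_{\alpha,n})/\log q_{2n}-\ell(V)|<\eps$.
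\item The stochastic sea of $T_{\alpha,n}$ has area greater than $1-\eps$.
\item The closure of the set of hyperbolic periodic points of $T_{\alpha,n}$ has area greater than $1-\eps$.
\end{enumerate}
\end{thm}

By Fubini's theorem, a typical $T_{\alpha,n}$ has these properties for all $V$ outside a set of small measure. The exponents in the theorem are infinite-time quantities: the word $a_1,\dots,a_{2n}$ is chosen once and then repeated forever.

\subsection{Comparison with random products and with the standard family}
When a fresh map is drawn at every step, positive exponents are known both for trace maps \cite{Ch,CDM} and for standard maps \cite{BXY}. Repeating one word is a different problem, since a single trace map can have KAM islands \cite{Br,FGLM}. Berger and Turaev \cite{BT} obtained positive entropy by perturbation, and Berger \cite{Be} constructed analytic maps with mixed behavior.

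The closest result is the recent theorem of OpenAI \cite{OA} that the standard map has positive entropy for all large parameters; see also \cite{Sl}. We take from \cite{OA} the plan of Sections \ref{s:can}--\ref{s:scales}: a cancellation estimate, a product estimate across a fast segment of an orbit, and a comparison of scales by means of a capped deficit. We prove all three in the form needed here.

The cancellation estimate of \cite{OA} uses a large parameter and the explicit form of the sine. We have neither. What must be excluded is that a short piece of an orbit carries the unstable lamination onto the stable one, so that the future undoes the growth of the past. We exclude this by counting. A given past displays at most about $e^{t}$ different local pictures of its lamination over $t$ scales, while a random future reproduces a given picture with probability at most about $e^{-2t}$.

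These local pictures are a version of the templates of Tsujii and Zhang \cite{TZ}. The probability bound and the constant $\ell(V)$ come from Hodge theory. Here we follow the method of Kontsevich and Forni \cite{Ko,Fo}, applied to the Teichm\"uller dynamics on character varieties considered in \cite{FG}.

\subsection{Some related questions}
Theorem \ref{t:main} says nothing about an individual word, and in particular it does not cover the Fibonacci map. It answers Franks' question only up to a set of small area.

\begin{quest}
Does every $T_{\alpha,n}$ have positive metric entropy on every $\S_V$? For fixed $V$, is a typical $T_{\alpha,n}$ ergodic?
\end{quest}

\section{Proof of Theorem \ref{t:main}}

We fix $V$ and write $\S=\S_V$ and $\ell=\ell(V)$. We choose an analytic metric on $\S$ with area $m$, and write $u\wedge v$ for the area pairing. Constants $c,C>0$ never depend on $n$. A property is \emph{typical} if its probability tends to one as $n\to\infty$.

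\subsection{The exponent along a random frequency}

Put $\tau_y=\tau$ and $\tau_z=\iota\tau\iota$. Use the coordinates
\begin{equation}\label{e:aa}
y=\cos\theta,\quad z=r\cos\phi,\quad x=r\cos(\phi+\theta),\qquad r^2=1+V/\sin^2\theta .
\end{equation}
In them $m$ is a multiple of $d\theta\,d\phi$, the angle $\theta$ ranges over an interval of length $\pi\ell$ centered at $\pi/2$, and $\tau_y(\theta,\phi)=(\theta,\phi+\theta)$.

Let $P$ be the natural extension of the Gauss measure to two-sided sequences $\omega=(a_i)$. Given the digits $a_i$, $i\le0$, the number $[a_1,a_2,\dots]$ has density between $\frac12$ and $2$. The \emph{letter} at time $k$ is
\[
g_k=T_{a_{2k+2}}T_{a_{2k+1}}=\tau_z^{a_{2k+2}}\tau_y^{a_{2k+1}} .
\]
The letters with $k<0$ form the \emph{past}, and the others form the \emph{future}. Let $F$ be the skew product that shifts the letters and applies $g_0$. It preserves $\mu=P\times m$. Let $D_{k,l}$ be the derivative along an orbit from time $k$ to time $l$.

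The involution $(x,y,z)\mapsto(2yz-x,z,y)$ conjugates each $T_a$ to its inverse, and $P$ is invariant under reversal. So all statements about $F$ have analogues for $F^{-1}$.

\begin{prop}\label{p:exp}
\leavevmode
\begin{enumerate}
\item There is $C$ such that, for every unit vector $v$, all $k\ge0$ and $t>0$, and every past,
\[
P\big(|D_{0,k}v|\le e^{-t}\mid\text{past}\big)\le Ce^{-2t}.
\]
\item $F$ is ergodic, with fiber exponents $\pm\lambda$, where $\lambda=\ell\pi^2/(6\log2)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Hodge norms.} Let $p\in\S$ be the class of a representation $\rho$. Then $T_p\S$ is the parabolic cohomology of the punctured torus with coefficients in $\operatorname{Ad}\rho$, and the intersection form is a constant multiple of the area form \cite{Go}. This cohomology equals $\mathcal Z/\mathcal B$, where $\mathcal Z$ consists of the closed $L^2$ forms and $\mathcal B$ is the closure of the differentials of compactly supported sections \cite{Zu}.

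For $\zeta$ in the upper half-plane $\mathbb H$, give the torus the conformal structure in which $a[A]+b[B]$ has length $|b-a\zeta|$. Let $\|v\|_\zeta$ be the $L^2$ norm of the harmonic representative of $v$. The Hodge star is a complex structure on $T_p\S$ compatible with the intersection form.

This structure depends holomorphically on $\zeta$. Indeed, the holomorphic $L^2$ forms are the kernel of the operator $\psi\mapsto\psi\wedge dz_\zeta$ on the complexification of $\mathcal Z$. This operator is affine in $\zeta$ and bounded below on $\mathcal B$, and its kernel has constant dimension one. So for a suitably oriented basis there is a holomorphic map $W:\mathbb H\to\mathbb H$ with
\begin{equation}\label{e:hodge}
\|se_1+te_2\|_\zeta^2=c\,|e_1\wedge e_2|\,\frac{|s+tW(\zeta)|^2}{\operatorname{Im}W(\zeta)} .
\end{equation}
Choosing compactly supported representatives continuously gives $\|v\|_i\le C|v|$. The reverse inequality follows, because the area elements are proportional.

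The structure in which the $k$th basis of the free group is square is
\[
(p_k\pm ip_{k-1})/(q_k\pm iq_{k-1}),
\]
which is at bounded hyperbolic distance from $\alpha+iq_k^{-2}$. By naturality and the Schwarz lemma,
\begin{equation}\label{e:ray}
|D_{0,k}v|\asymp\|v\|_{\alpha+iq_{2k}^{-2}} .
\end{equation}
By \eqref{e:hodge}, the function $\|v\|_\zeta^{-2}$ is positive and harmonic, and it is at most $C$ at $\zeta=i$. The weak-type inequality for its vertical maximal function gives (1).

\emph{Ergodicity.} An invariant function is measurable with respect to the future and $p$, because $F$ is the natural extension of the one-sided skew product. It is likewise measurable with respect to the past and $p$. Since $P$ is equivalent to the product of its two halves, the function depends only on $p$. It is then invariant under $\tau_y$ and $\tau_z$, and hence constant by Goldman's theorem \cite{Go}.

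\emph{The exponent.} The hyperbolic Laplacian of $\log\|v\|_\zeta$ is $j/2$, where $j\in[0,1]$ is the hyperbolic Jacobian of $W$. It does not depend on $v$. The function $\bar j=\int j\,dm$ is $\mathrm{SL}(2,\Z)$-invariant; let $J$ be its mean over the modular surface.

By Green's formula and the equidistribution of large discs, the mean of $\log\|v\|_\zeta$ over $p$ and over the circle of radius $R$ is $(J/2+o(1))R$. By (1), a fixed vector $v$ almost surely grows at the top exponent. So \eqref{e:ray} and L\'evy's theorem give $\lambda=J\pi^2/(6\log 2)$. It remains to show that $J=\ell$.

Let $X_\infty,X_0,X_1$ be the Hamiltonian fields of $z,y,x$. These are the half-traces of the curves that are short at the cusps $\infty,0,1$. The forms $\beta_s=\int *d\log\|X_s\|_\zeta\,dm$ are bounded and equivariant, and $d\beta_s=\frac12\bar j\,dA$.

Apply Stokes' theorem to $\beta_\infty$ on the standard fundamental domain, which has area $\pi/3$. The vertical sides cancel and the cusp contributes nothing. Folding the bottom arc by $\zeta\mapsto-1/\zeta$ gives
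\[
\frac{\pi J}6=\int_i^{e^{i\pi/3}}(\beta_\infty-\beta_0)=\big|\vartheta(e^{i\pi/3})-\vartheta(i)\big| .
\]
Here $\vartheta(\zeta)$ is the mean of the oriented Hodge angle, taken in $(0,\pi)$, from the line of $X_\infty$ to the line of $X_0$. The second equality holds because this angle is $\arg W$, while $\log(\|X_0\|/\|X_\infty\|)=\log|W|$.

The symmetry of order two gives $\vartheta(i)=\pi/2$. At $e^{i\pi/3}$ the three consecutive angles between the three lines have equal means. Their sum is $\pi$ or $2\pi$, according to the sign of the product of the three Poisson brackets. These brackets are proportional to
\[
\hat x=x-yz,\qquad \hat y=y-zx,\qquad\hat z=z-xy .
\]
Hence $J=|1-2m(\hat x\hat y\hat z>0)|$.

We claim that almost everywhere
\begin{equation}\label{e:signs}
1_{x\hat y\hat z>0}+1_{y\hat z\hat x>0}+1_{z\hat x\hat y>0}+1_{xyz<0}=1+2\cdot1_{\hat x\hat y\hat z>0}.
\end{equation}
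By changing the signs of two coordinates, we may assume that $\hat x,\hat y,\hat z$ have the same sign. If they are positive, the identity $-Vx=\hat y\hat z+(1-x^2)\hat x$ and its analogues give $x,y,z>0$. If they are negative, at most one of $x,y,z$ is positive, since $x,y>0$ would give $x<yz<y<zx<x$. In both cases \eqref{e:signs} holds.

In the coordinates \eqref{e:aa}, each of the conditions $\hat x\hat z>0$ and $xz<0$ holds on a proportion $\theta/\pi$ of the circle. So each term on the left of \eqref{e:signs} has mean $(2-\ell)/4$. Thus $2m(\hat x\hat y\hat z>0)=1-\ell$, and $J=\ell$.
\end{proof}

\subsection{Expanding curves and templates}

We use Pesin theory for skew products \cite{BRH,KL} in the following form.
\begin{itemize}
\item The line $E^u$ and the curve $W^u$ depend on the past and $p$. The line $E^s$ and the curve $W^s$ depend on the future and $p$.
\item Both laminations are absolutely continuous.
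\item For $0\ne v\in E^u$ there is a unique \emph{affine parametrization} $\gamma:\R\to W^u$ with $\gamma(0)=p$ and $\gamma'(0)=v$. It is characterized by $|\gamma_l'(h)|/|\gamma_l'(0)|\to1$ as $l\to-\infty$, where $\gamma_l$ is the image of $\gamma$ at time $l$. The same holds for $W^s$.
\end{itemize}

Choose uniform holomorphic charts centered at the points of $\S$. In these charts $g_k$ is holomorphic on a ball of radius $1/L_k$, with first and second derivatives bounded by $L_k$. Here $\log L_k\le C\log(a_{2k+1}+a_{2k+2})$, which is integrable.

Put $\eta=\lambda/100$. Let $(v_k)$ be a \emph{solution}, that is, an orbit of a tangent vector. Time $j$ is \emph{$K$-regular for $v$ from time $i$} if, for all $i\le k\le l\le j$, each of the numbers
\[
\Big|\log\frac{|v_l|}{|v_k|}-\lambda(l-k)\Big|,\qquad\log\|D_{k,l}\|-\lambda(l-k),\qquad\log L_k
\]
is at most $K+\eta(j-k)$. A point $(\omega,p)$ is $K$-regular if time $0$ is $K$-regular for $E^u$ from time $-\infty$. Almost every point is $K$-regular for some $K$.

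The \emph{slope} of a line at $\gamma(h)$ is the number $\sigma$ for which the line contains $\nu+\sigma\gamma'$. Here $\nu\perp\gamma'$ and $\gamma'\wedge\nu=1$. Thus, up to a fixed sign, $\sigma$ is the cotangent of the angle with $\gamma'$ divided by $|\gamma'|^2$.

\begin{lem}\label{l:curve}
Let $j$ be $K$-regular for $v$ from time $i$, with $|v_j|=1$. Let $\gamma_i(h)=v_ih+O(|v_ih|^2)$ be holomorphic for $|v_ih|\le c$. Put $R_l=c_Ke^{(\lambda-5\eta)(j-l)}$, with $c_K$ small.
\begin{enumerate}
\item For $i\le l\le j$ and $|h|\le R_l$, the curve $\gamma_l$ is holomorphic and
\[
|\gamma_l'(h)-v_l|\le|v_l|\,|h|/(10R_l).
\]
\item From time $l$ to time $l+1\le j$, the slope of every line changes by the same function $r_l(h)$. For $|h|\le R_{l+1}/2$, this function differs from a quadratic polynomial by at most $C_K|h|^3e^{-\lambda(j-l)/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $|\gamma_k(h)|\le2|v_kh|$ for $k<l$. Propagating the nonlinear terms to time $l$ gives
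\[
\frac{|\gamma_l(h)-v_lh|}{|v_lh|}\le C|h|\sum_{k\le l}\|D_{k,l}\|\,L_k^2\,\frac{|v_k|^2}{|v_l|}.
\]
A term created by $g_k$ is in fact propagated by $D_{k+1,l}$ and carries only one factor $L_k$. With this saving, regularity bounds it by $C_Ke^{-(\lambda-5\eta)(j-k)}$. So the left side is at most $C_K|h|e^{-(\lambda-5\eta)(j-l)}$. Induction and Cauchy's estimate give (1).

Area preservation gives $Dg_l\,\nu_l=\nu_{l+1}+r_l\gamma_{l+1}'$. By (1), $r_l$ is holomorphic on $|h|\le R_{l+1}$ and bounded there by $C_Ke^{(2\lambda+4\eta)(j-l)}$. Cauchy's estimate gives (2).
\end{proof}

Letting $i\to-\infty$ shows that the affine parametrization satisfies these bounds.

Let $\mathcal Y$ be the space of measurable functions on $\R$, with the topology of local convergence in measure, modulo polynomials of degree at most two. Give it a translation-invariant metric. Rescaling, $f(h)\mapsto e^{2s}f(e^{-s}h)$, is a continuous flow on $\mathcal Y$.

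For $0\ne v\in E^u$, take the slope of $E^s$ along $\gamma_l$ as a function of $h$. By Lemma \ref{l:curve}(2), its class in $\mathcal Y$ converges as $l\to-\infty$. The limit $Y(\omega,p,v)$ is the \emph{template}. It is invariant under the dynamics, and moving $p$ along $W^u$ translates it.

For a unit vector $v$ put
\[
Y_s=Y(\omega,p,e^{-s}v),\qquad s_k=\log|D_{0,k}v| .
\]
Then $Y_s$ is the rescaling of $Y_0$, and $Y_{s_k}$ is the unit template at time $k$. We write $Y^-_s$ for the corresponding objects for $F^{-1}$.

We will use the following consequence of the ergodic theorem.
\begin{itemize}
\item[$(*)$] Given $\eps>0$, let $B$ be large and let $\mu(\mathcal K)$ be close enough to one. Typically, all but $\eps n$ integers in $[0,\lambda n]$ lie within $B$ of some $s_k$ with $F^k(\omega,p)\in\mathcal K$.
\end{itemize}
Indeed, the steps that start outside $\mathcal K$, or have $s_{k+1}-s_k>B$, cross few integers.

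\subsection{The template determines the stable line}

Passing to $\mathcal Y$ appears to discard the slope at $p$. We show that the nonlinearity of the maps restores it.

\begin{lem}\label{l:homoclinic}
Every set of full measure contains two points $(\omega,p)$ and $(\omega,p')$ with the following property. They lie on a common unstable curve and on a common stable curve, and for affine parametrizations $\gamma_u,\gamma_s$ of these curves, $|\gamma_u'\wedge\gamma_s'|$ takes different values at $p$ and $p'$.
\end{lem}

\begin{proof}
By Proposition \ref{p:exp}(1) and its reversal, $E^s$ and $E^u$ are almost everywhere transverse to the level curves of $y$ and of $z$. Choose a past and an unstable arc that crosses $\{y=0\}$ transversally. Choose a future and a stable arc that crosses $\{z=0\}$ transversally. Such choices have positive probability.

Insert the letter $\tau_z^A\tau_y^A$ between this past and this future, and compare the two arcs between the two twists. As $A\to\infty$, their transverse intersections become dense near a point with $y=z=0$. By \eqref{e:aa}, the pairing at an intersection is
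\[
A^2\Big(f(y)g(z)\sqrt{1+\frac V{(1-y^2)(1-z^2)}}+o(1)\Big),
\]
with $f$ and $g$ continuous and positive. The square root is, up to a constant, the Poisson bracket of $\arccos y$ and $\arccos z$. It is not a product of a function of $y$ and a function of $z$. So two of the pairings differ when $A$ is large.

Finally, a null set meets almost every unstable curve in a set of zero length. By absolute continuity, almost no stable curve passes transversally through that set. Hence, for almost all choices and every $A$, the intersection points lie in the given set of full measure.
\end{proof}

\begin{prop}\label{p:rigid}
On a set of full measure, $E^s$ is a function of the past, the point $p$, the unit vector $v\in E^u$ and the template $Y_0$.
\end{prop}

\begin{proof}
Let $Q_{\omega,p}$ be the conditional law of the sequence given these data, and draw $\omega'$ from it. The slopes of $E^s(\omega)$ and $E^s(\omega')$ along $W^u(p)$ then differ almost everywhere by a polynomial $q$ of degree at most two.

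All points of one unstable curve induce the same partition of the futures, and $p$ is independent of the future. By absolute continuity and Fubini's theorem, there is therefore an invariant set of full measure on which two things hold. First, points of the same unstable curve have the same $Q$. Second, for $Q$-almost every $\omega'$, the difference of slopes equals $q$ at the base point itself. We must show that $q=0$ almost surely.

Suppose not. Then there are $B$ and $e\in\{0,1,2\}$ such that the following event has probability $\beta>0$: $q$ has degree $e$, its coefficients are at most $B$ in modulus, and its constant and leading coefficients are at least $1/B$ in modulus.

Let $f(\omega,p)$ be the $Q$-probability of this event. Let $\mathcal K$ be a compact set of measure greater than $1-\beta/5$ on which $E^u$ and $E^s$ are continuous and transverse. Put
\[
g(\omega,p)=1_{\mathcal K^c}(\omega,p)+Q_{\omega,p}\{\omega':(\omega',p)\notin\mathcal K\}.
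\]
Then $\int f>2\int g$.

Take $p,p'$ from Lemma \ref{l:homoclinic}, generic for $f$ and $g$. Let $p_k,p_k'$ be their images at time $k$. For infinitely many $k>0$ we have $f(p_k)>g(p_k)+g(p_k')$. For each such $k$ there is $\omega'$ for which the event holds at $p_k$, and for which both points lie in $\mathcal K$ with both sequences.

Let $\gamma$ be the affine parametrization with unit speed at $p_k$. Then $p_k'=\gamma(h_k)$ with $|h_k|\to\infty$. Since $\dist(p_k,p_k')\to0$, the lines $E^u$, $E^s(\omega)$ and $E^s(\omega')$ at the two points become close. The formula for slopes therefore gives
\[
\frac{q(h_k)}{q(0)}\,|\gamma'(h_k)|^2\to1 .
\]

The pairing $\gamma_u'\wedge\gamma_s'$ is invariant under the dynamics, and the ratio of the stable speeds at $p_k$ and $p_k'$ tends to one. So $|\gamma'(h_k)|$ tends to the ratio of the two pairings, which is finite, positive and different from one. But $|q(h_k)/q(0)|$ equals one if $e=0$, and tends to infinity otherwise. This is a contradiction.
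\end{proof}

\subsection{Independent words have different templates}

\begin{prop}\label{p:sep}
There is $r>0$ with the following property. For a typical pair of independent sequences $\omega,\omega'$, there are sets $G,G'\subset\S$ of area $1-o(1)$ such that the following holds. For all $p\in G$ and $p'\in G'$, all choices of unit vectors, and every $t\in[0,0.9\lambda n]$, at least $rn$ integers $i\in[0,\lambda n/10]$ satisfy
\[
\dist\big(Y_{t+i}(\omega,p),\,Y^-_i(\omega',p')\big)>r .
\]
\end{prop}

\begin{proof}
Put $\eps=10^{-3}$.

\emph{Step 1: there are few pictures of the past.} Let $r>0$ be arbitrary. We construct a list, depending only on $\omega'$, of at most $e^{(1/10+\eps)\lambda n}$ sequences $(\Theta_i)$ in $\mathcal Y$. For typical $(\omega',p')$, one sequence on the list will satisfy $\dist(Y_i^-,\Theta_i)\le r$ for all but $rn$ integers $i\in[0,\lambda n/10]$.

Extend $F^{-1}$ by the sign of the unit vector and by a circle coordinate $u\in[0,1)$, which moves by $u\mapsto u+s_1\bmod1$. This extension is isometric. By Ruelle's inequality \cite{BB}, each of its ergodic components has entropy at most $\lambda$ relative to $\omega'$.

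At each step record three things: the integer $\lfloor u+s_1\rfloor$; the number $u$, to precision $\varrho$; and the unit template, to precision $\varrho$, if it lies in a large compact set. This is a partition of finite entropy. By the relative Shannon--McMillan theorem \cite{KL}, the typical names of length $(1/10+\eps/2)n$ number at most $e^{(1/10+\eps)\lambda n}$.

A name determines every $s_k$ to within $2\varrho$. If $\varrho$ is small, then by $(*)$ and the continuity of rescaling it determines all but $rn$ of the $Y_i^-$ to within $r$. This gives the list.

\emph{Step 2: a picture predicts the future.} Fix a large integer $b$. Choose a compact set $\mathcal K$ of triples $(\omega,p,v)$, of measure greater than $1-\eps$, consisting of $K$-regular points. We require that Proposition \ref{p:rigid} hold on $\mathcal K$, that $E^s$ and $Y_0$ be continuous there, and that
\[
\|D_{0,b}|_{E^s}\|\le e^{-(1-\eps)\lambda b},\qquad\|D_{0,b}\|\le e^{(1+\eps)\lambda b}.
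\]
By compactness there is $r_1>0$ with the following property. Take two points of $\mathcal K$ with the same past, $p$ and $v$. If their templates $Y_s$ are $2r_1$-close for some $s\in[0,1]$, then their stable lines make an angle at most $e^{-2\lambda b}$.

Fix the past, $p$, $v$, a sequence $\Theta$ and a number $t$. At time $k$ put $i=\lceil s_k-t\rceil$ and $s=t+i-s_k$. Look for a point of $\mathcal K$ that has the current past, point and unit vector, and whose template $Y_s$ is $r_1$-close to $\Theta_i$. If there is one, let $\xi_k$ be a unit vector in its stable line. The vector $\xi_k$ depends only on the letters before time $k$.

Call $k$ \emph{predicted} if the actual orbit is in $\mathcal K$ at time $k$ and $\dist(Y_{t+i},\Theta_i)\le r_1$. In that case
\[
|D_{k,k+b}\,\xi_k|\le2e^{-(1-\eps)\lambda b}.
\]
This inequality depends only on the letters before time $k+b$. By Proposition \ref{p:exp}(1), its probability given the letters before time $k$ is at most $Ce^{-2(1-\eps)\lambda b}$.

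Suppose that at least $(1/10-3\eps)n$ times $k\le n$ are predicted. Then a proportion $1/b$ of them lie in one residue class modulo $b$. So this event has probability at most
\[
b\,2^{1+n/b}\big(Ce^{-2(1-\eps)\lambda b}\big)^{(1/10-3\eps)n/b}\le e^{-0.19\lambda n},
\]
if $b$ and $n$ are large.

\emph{Step 3.} Take a grid of values of $t$, fine enough that rescaling by one mesh moves the relevant templates of $\mathcal K$ by at most $r_1/3$. The list of Step 1 is independent of $\omega$. Summing over the list and the grid, we find that typically no pair $(\Theta,t)$ has $(1/10-3\eps)n$ predicted times.

By regularity, at most $C_K$ visits to $\mathcal K$ share the same $i$. Take $r<\min(r_1/3,\eps/(4C_K))$. If the conclusion failed for typical points $p$ and $p'$, the ergodic theorem would give at least $(1/10-3\eps)n$ predicted times for a nearby grid value of $t$. Fubini's theorem now gives $G$ and $G'$.
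\end{proof}

\subsection{Blocks of the periodic word}

Cut the word of the theorem into three \emph{blocks} whose lengths differ by at most one. From now on $n$ denotes the length of a block; the differences are absorbed in terms $o(n)$.

The law of the word has bounded density with respect to the law of three independent blocks. So we may assume that block $a\in\Z/3$ consists of the first $n$ letters of $\omega^a$, where $\omega^0,\omega^1,\omega^2$ are independent with law $P$.

Fix a typical triple. Then $\sum\log L_k\le Cn$ over each block. Moreover, there are sets $G_a\subset\S$ of area $1-o(1)$ such that the orbit of $(\omega^a,p)$, $p\in G_a$, has the following properties.
\begin{itemize}
\item[(G1)] For $0\le k\le l\le n$, the lines $E^u$ and $E^s$ grow between times $k$ and $l$ by $e^{\pm\lambda(l-k)+o(n)}$. Their angle and $L_k$ are $e^{o(n)}$.
\item[(G2)] The ergodic theorem, with uniform error $o(n)$, and $(*)$ hold in both directions of time for the finitely many sets chosen below. These sets do not depend on $n$.
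\item[(G3)] Proposition \ref{p:sep} holds for any two different blocks, with the backward orbit started at any of the times $\lfloor hn/10\rfloor$, $1\le h\le10$.
\item[(G4)] The derivative over this block and the next one has norm $e^{2\lambda n+o(n)}$.
\end{itemize}

We now repeat the three blocks periodically. With the uniform measure on $\S\times\Z/3$, this gives a stationary process indexed by blocks. From here on $\E$ and $\Pr$ refer to this measure. We write $p_i$ for the point at the start of block $i$, and put
\[
\beta_i=\min\big(1,\,e^{C_1n}\dist(p_i,G_{i\bmod3})\big),
\]
with $C_1$ large. If $\beta_i<1$, we choose a nearest point of $G_{i\bmod 3}$, up to a factor two, and call its orbit the \emph{reference orbit}. The two orbits and their derivatives agree throughout the block up to $e^{-10\lambda n}$.

Choose $\Lambda=(\lambda+o(1))n$ and a constant $A\ge1$ so that the derivative over block $i$ has norm at most $e^{(1+A\beta_i)\Lambda}$. For an interval $I$ of blocks define
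\[
d(I)=\frac{\log\|D_I\|}\Lambda,\qquad\df(I)=|I|-d(I)+(A+1)\sum_{i\in I}\beta_i,\qquad f(I)=\frac{\df(I)}{|I|}.
\]
Then $\df(I)\ge\sum_I\beta_i$ and $f(I)\le A+2$. For adjacent intervals put
\[
\can(I,I')=d(I)+d(I')-d(I\cup I')\ge0 .
\]
Then $\df(I\cup I')=\df(I)+\df(I')+\can(I,I')$.

Let $t$ be a solution starting at block $0$. Its \emph{defect} in block $i$ is
\[
\delta_i=1-\Lambda^{-1}\log(\text{growth of }t\text{ in block }i)+(A+1)\beta_i\ \ge\beta_i .
\]
Given $\delta_*>0$, call $i$ a \emph{Pliss block} if $\delta_{i'}+\dots+\delta_i\le\delta_*(i-i'+1)$ for all $0\le i'\le i$. By the maximal inequality, at most $\sum\delta_i/\delta_*$ blocks are not Pliss blocks. A letter time is \emph{central} if it lies in the middle four fifths of its block.

\begin{lem}\label{l:pliss}
There is $\delta_*>0$ such that the following holds for every $K$ and all large $n$.
\begin{enumerate}
\item If $\delta_i\le\delta_*$, then after the first $n/20$ letters of block $i$, the solution $t$ makes an angle at most $e^{-cn}$ with the reference line $E^u$.
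\item If $i$ is a Pliss block and the reference orbit is $K$-regular at a central time $j$, then $j$ is $(K+1)$-regular for $t$ from time $0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), decompose $t$ along $E^u$ and $E^s$ and use (G1). The unstable component is initially at least $e^{-\delta_*\Lambda-o(n)}|t|$, and so it dominates after $n/20$ letters.

For (2), the inequalities in which $k$ lies after the first $n/20$ letters of block $i$ are inherited from the reference orbit. In the other inequalities $j-k\ge n/20$.

On any part of block $i'$, the logarithmic growth of $t$ differs from $\lambda$ times the length by at most $C\delta_{i'}n+o(n)$. The same bound holds for the excess of the logarithmic norm and for $\log L_k$. If $\beta_{i'}<1$ this follows from (G1), and otherwise it follows from $\delta_{i'}\ge1$. By the Pliss condition, these errors add up to at most $(C\delta_*+o(1))(j-k)$. This is at most $\eta(j-k)$ when $\delta_*$ is small.
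\end{proof}

The lemma also applies in reversed time.

Fix a finite area-preserving analytic atlas of $\S$, with compact cores that cover $\S$. A \emph{coordinate line} is a horizontal or vertical segment of a chart, parametrized by its coordinate $\theta$.

\subsection{Long cancellations are rare}\label{s:can}

Let $t(\theta)$ be the tangent solution of a coordinate line at time $0$. Fix a point $\theta$ and a Pliss block for $t(\theta)$. By Lemma \ref{l:pliss}(1), at the central times of this block we have
\[
\log|t_j|=S_0+s_j+o(1).
\]
Here $S_0$ is constant, and $s_j$ is computed along the reference orbit. At \emph{scale} $S$ we parametrize the line by $h=e^S(\theta'-\theta)$, and we measure slopes at time $0$ in this parametrization.

\begin{lem}\label{l:compare}
Given $\eps,R,B>0$, there are a set $\mathcal K$ with $\mu(\mathcal K)>1-\eps$ and a constant $B'$ with the following property. For every large $k$ there is $\varrho>0$ such that the following holds for large $n$.

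Let $j$ be a central time of a Pliss block at which the reference orbit lies in $\mathcal K$, and let $|S-\log|t_j(\theta)||\le B$. Then there are a quadratic polynomial $q$, a representative $Y$ of $Y_{S-S_0}$, and a set $H\subset[-R,R]$ whose complement has measure at most $\eps$, such that:
\begin{enumerate}
\item $|S-\log|t_j(\theta')||\le B'$ for $|h|\le R+1$, and $|Y|\le B'$ on $H$;
\item if $h\in H$ and $|h'-h|\le\varrho$, and a vector $u$ based at the point $h'$ satisfies $|u_{j+k}|\le e^{-\lambda k/2}|u_j|$, then its slope differs from $q(h')+Y(h)$ by at most $\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a compact set $\mathcal K$ of $K$-regular points on which $E^u$ is continuous. By Egorov's theorem, we may also require the following for every large $k$. On the relevant window of $W^u$, outside a set of parameters of measure $\eps$, the line $E^s$ makes an angle at least $c$ with $W^u$, and it is contracted by at least $e^{-\lambda k/2}$ over the next $k$ letters. Let $H$ be the set of remaining parameters.

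By Lemmas \ref{l:pliss} and \ref{l:curve}(2), there is $k_1$ such that the slopes at times $0$ and $j-k_1$ differ on the window by a quadratic polynomial, up to $\eps/4$. Likewise, the template differs from the reference slope at time $j-k_1$ by a quadratic polynomial, up to $\eps/4$. We take for $Y$ the representative given by this comparison.

As $n\to\infty$, the images of the coordinate line at times between $j-k_1$ and $j+k$ approach the affine unstable curves of the reference orbit. The convergence is uniform, and $C^1$ on the window. Indeed, by Lemma \ref{l:curve}(1) these images form normal families. Any limit satisfies the bounds of that lemma at all past times, and these bounds characterize the affine parametrization.

Compactness of $\mathcal K$ now gives (1). It also shows that the functions $r_l$, $j-k_1\le l<j$, of the two curves are close and equicontinuous.

It remains to compare the slopes at time $j$. Let $\varrho$ be small. By continuity, the direction of $E^s$ at the parameter $h\in H$, moved to the actual point $h'$, is still contracted by $2e^{-\lambda k/2}$. Area is preserved, so this direction makes an angle at most $Ce^{-\lambda k}$ with $u_j$. For large $k$ this gives (2).
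\end{proof}

For $\delta_1>0$, let $\mathcal E(i,N)$ be the following event. We have $\sum_{i-N\le l<i+N}\beta_l\le\delta_1N$, and some unit vector at $p_i$ has length at most $e^{-(1-\delta_1)N\Lambda}$ both $N$ blocks later and $N$ blocks earlier.

\begin{prop}\label{p:can}
There are $\delta_1,c_1,N_0>0$ such that $\Pr(\mathcal E(i,N))\le Ce^{-c_1N\Lambda}$ for all $N\ge N_0$ and all large $n$.
\end{prop}

\begin{proof}
Take $i=0$ and put $T=N\Lambda$. The contracted vector $u$ makes an angle at least $c$ with one of the coordinate directions. By Fubini's theorem it suffices to consider one coordinate line, and to show that the corresponding set $\mathcal F$ of parameters has measure less than $e^{-c_1T}$. Suppose that it does not.

Choose $u(\theta)$ measurably on $\mathcal F$. Since $|t\wedge u|\ge c$, the solution $t$ grows by at least $ce^{(1-\delta_1)T}$ in both directions of time. So, on each side, the defects of $t$ add up to at most $C\delta_1N$. The same holds for the defects of $u$, read toward time $0$.

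\emph{Choice of constants.} Let $r$ be as in Proposition \ref{p:sep}. Choose $R$ and $\eps$ so that two functions are $r$-close in $\mathcal Y$ whenever they differ by a quadratic polynomial, up to $3\eps$, on all of $[-R,R]$ except a set of measure $4\eps$. Choose $B$, and decrease $\eps$, so that $(*)$ leaves at most $rn/4$ exceptional scales in a block. Apply Lemma \ref{l:compare} in both directions of time, with $B+2$ in place of $B$.

Next we choose a large $k$, then a small $\varrho$, and finally $c_1,\delta_1,N_0$.

\emph{A point of density.} Call an integer scale $S$ \emph{spoiled} for $\theta'\in\mathcal F$ if, on one of the two sides, there is a central time $j$ with the following two properties. First, $|S-\log|t_j(\theta')||\le B'+1$. Second, $u(\theta')$ is not contracted by $e^{-\lambda k/2}$ over the next $k$ letters on that side.

Each such time spoils at most $2B'+3$ scales. By (G2) and Lemma \ref{l:pliss}(1) applied to $u$, such times form an arbitrarily small proportion of all times, if $k$ is large and $\delta_1$ is small. So the spoiled scales form an arbitrarily small proportion of $[0,T]$, uniformly in $\theta'$.

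Let $\nu$ be normalized Lebesgue measure on $\mathcal F$. Let $I_S(\theta)$ be the dyadic interval containing $\theta$ of length about $R_1e^{-S}$, where $R_1\gg R/r$. Divide it into $2^b$ equal pieces of length at most $\varrho e^{-S-1}$.

Consider the relative entropy, with respect to the uniform distribution on these pieces, of $\nu$ conditioned on $I_S(\theta)$. By the chain rule, the sum over $S$ of the $\nu$-means of these entropies is at most $b(c_1T+C)$; compare \cite{HS}. So for small $c_1$ the conditional distribution is nearly uniform for most pairs $(\theta,S)$. By Markov's inequality, for most pairs it also gives small mass to the points for which $S$ is spoiled.

Hence there is $\theta\in\mathcal F$ for which all integers $S\in[0,T]$, apart from a proportion much smaller than $r$, have the following property.
\begin{itemize}
\item[(D)] The interval $I_S(\theta)$ contains all $\theta'$ with $|\theta'-\theta|\le(R+1)e^{-S}$. Apart from a total length $\eps e^{-S-1}$, it is covered by pieces that contain a point of $\mathcal F$ for which $S$ is not spoiled.
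\end{itemize}

\emph{Choice of blocks.} The values of $\log|t(\theta)|$ in a block fill a range of length $O(\Lambda)$, and few blocks fail to be Pliss blocks. So we can find an interval of scales of length $10\Lambda$ that meets only the ranges of Pliss blocks, on both sides, and contains at most $rn/4$ integers where (D) fails.

In this interval choose a forward block, and a central tenth of a backward block, so that the range of the latter lies well inside the central range of the former. We can arrange that the two blocks are different modulo $3$. Indeed, moving one block further on both sides preserves the overlap and changes the difference of the indices by $2$.

\emph{The contradiction.} Consider the scales $S$ in the range of this tenth that correspond to the integers $i$ of Proposition \ref{p:sep}. For all but $3rn/4$ of them, (D) holds at $\lfloor S\rfloor$ and Lemma \ref{l:compare} applies on both sides.

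Fix such a scale. For all $h\in[-R,R]$ outside a set of measure $3\eps$, we have $h\in H^+\cap H^-$, and there is an unspoiled point $h'$ within $\varrho$ of $h$. The slope of $u$ at $h'$ is the same number for the future and for the past. Therefore
\[
|Y^+(h)-Y^-(h)-q(h')|\le2\eps,\qquad q=q^--q^+ .
\]
Since $|Y^\pm|\le B'$, the coefficients of $q$ are bounded in terms of $B'$ and $R$. For small $\varrho$ we may thus replace $q(h')$ by $q(h)$, at the cost of $\eps$. So the two templates are $r$-close at scale $S$. This contradicts (G3).
\end{proof}

Put $\delta_2=\delta_1/3$.

\begin{lem}\label{l:junction}
Let $I^-$ and $I^+$ be adjacent intervals of length at least $N$ that meet at $i$. Suppose that removing the $N$ blocks next to $i$ lowers each of $\df(I^\pm)$ by at most $\delta_2N$. If $\mathcal E(i,N)$ does not occur, then $\can(I^-,I^+)\le3N$.
\end{lem}

\begin{proof}
The hypothesis bounds $\sum\beta_l$ over these $2N$ blocks by $2\delta_2N$. It also shows that removing the $N$ blocks lowers $d(I^\pm)$ by at least $(1-\delta_2)N$.

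Let $u^\pm$ be the unit vectors at $p_i$ that are most contracted along $I^\pm$. After $N$ blocks on its own side, each has length at most $e^{-(1-\delta_2)N\Lambda}$. If $|u^-\wedge u^+|<e^{-3N\Lambda}$, then $u^+$ witnesses $\mathcal E(i,N)$; here we assume, as we may, that $A\delta_1<1$. Otherwise, use the inequality
\[
\|D_{I^-\cup I^+}\|\ge|u^-\wedge u^+|\,\|D_{I^-}\|\,\|D_{I^+}\|.\qedhere
\]
\end{proof}

\subsection{A product estimate across a fast interval}

\begin{prop}\label{p:bridge}
After decreasing $\delta_1$ and increasing $N_0$, there are $c_2,C>0$ with the following property. Let $L\ge N_0$. Let $\psi,\psi'\ge0$ be functions on $\S\times\Z/3$ with Lipschitz constants at most $e^{c_2L\Lambda}$. Then
\[
\E\big[\psi(p_0)\,\psi'(p_L)\,1_{f([0,L])\le\delta_1}\big]\le C\big(\E\psi+e^{-c_2L\Lambda}\big)\big(\E\psi'+e^{-c_2L\Lambda}\big).
\]
\end{prop}

\begin{proof}
Fix the residue modulo $3$. Suppose that $f([0,L])\le\delta_1$. One coordinate direction at time $0$ grows by at least $c\|D_{[0,L]}\|$. So does one coordinate direction at block $L$, in reversed time. Their defects add up to at most $2\delta_1L$ each.

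By Lemma \ref{l:pliss} and (G2), there is a fixed $K$ for which a definite proportion of the letter times $j$ in the middle third have the following property. The time $j$ is $K$-regular for both solutions, and the angle between the solutions at time $j$ is at least $1/K$.

After averaging over $j$ and summing over charts, it suffices to bound the integral over the set $E$ of points with this property at one given time $j$. View $E$ at time $j$. Cut it into boundedly many parts, according to the position of the point and the two directions.

By Lemma \ref{l:curve}, each part lies in a box of fixed size with the following structure. Through each of its points passes a nearly horizontal graph $U$ and a nearly vertical graph $U'$, and both cross the box. They are images of coordinate lines from the two ends of the interval. Two graphs $U$ are equal or disjoint, and the same holds for the graphs $U'$.

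Label $U$ by its height $a$ on the vertical axis of the box. Label $U'$ by its position $a'$ on the horizontal axis. The graphs $U$ are level curves of a transported chart coordinate. By area preservation, the gradient of this coordinate has the same length as the transported tangent vector. By Lemma \ref{l:curve}(1), this length varies by a bounded factor along $U$. Hence $|\nabla a|\asymp1$ along each $U$, and likewise $|\nabla a'|\asymp1$ along each $U'$.

The map $(a,a')$ is injective on our part of $E$, and its Jacobian there is comparable to one. So the integral is at most
\[
C\int\max_{U}\psi\,da\cdot\int\max_{U'}\psi'\,da' ,
\]
where the integrals run over the labels that occur.

At time $0$ the curve $U$ has length at most $e^{-cL\Lambda}$. For small $c_2$, the oscillation of $\psi$ on it is therefore at most $e^{-c_2L\Lambda}$. By the coarea formula, the first integral is at most $C(\E\psi+e^{-c_2L\Lambda})$. The second is bounded in the same way.
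\end{proof}

\subsection{Passage to infinite time}\label{s:scales}

Let $u$ range over powers of two, and put $e(u)=\E f([0,u])$. This sequence is nondecreasing.

\begin{prop}\label{p:scales}
We have $\sup_ue(u)\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
We use the avalanche principle \cite[Proposition 2.2]{GS} in the following form. Let $I_1,\dots,I_k$ be at most $M$ consecutive intervals of length $u$. Suppose that $d(I_l)\ge u/2$ and $\can(I_l,I_{l+1})\le u/5$. Then, for large $n$,
\begin{equation}\label{e:ap}
\df\Big(\bigcup I_l\Big)=\sum\df(I_l)+\sum\can(I_l,I_{l+1})+O(Me^{-u\Lambda/2}).
\end{equation}
Together with (G1) and (G4), this gives $e(u)\to0$ as $n\to\infty$ for every fixed $u$.

\emph{Step 1: two preliminary bounds.} For adjacent intervals $I,I'$ of length $u$, define the \emph{weight}
\[
(f(I)-f(I'))^2+\can(I,I')/u,
\]
and let $w(u)$ be its mean. We have $\E\can(I,I')/u=2(e(2u)-e(u))$. Moreover,
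\[
\tfrac14(f(I)-f(I'))^2\le\tfrac12\big(f(I)^2+f(I')^2\big)-f(I\cup I')^2+C\can(I,I')/u .
\]
Both expressions telescope, so
\begin{equation}\label{e:w}
\sum_{u\le U}w(u)\le Ce(2U).
\end{equation}

Next, apply Lemma \ref{l:junction} with $N=\max(N_0,\lceil(\df I+\df I')/\delta_2\rceil)$. If $N>u$, use instead the trivial bound $\can(I,I')\le Cu$. With Proposition \ref{p:can}, this gives
\begin{equation}\label{e:double}
e(2u)\le Ce(u)+C/u+o(1),
\end{equation}
where $o(1)$ is uniform in $u$.

\emph{Step 2: the set-up.} We will choose constants in the order $C_0,\delta,\kappa,\varpi,\theta,M,u_*$. The last two are large powers of two. The constants $C$ below do not depend on $M$, while $C_M$ may.

Take $u\ge u_*$. Divide $I=[0,Mu]$ into \emph{units} $I_1,\dots,I_M$ of length $u$. Write $f_k=f(I_k)$, and let $w_k$ be the weight of $I_k,I_{k+1}$. A bar denotes the sum over $k$ divided by $M$.

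We discard the events $\mathcal E(i,N)$ for which $i$ is an endpoint of a unit and $N\ge\theta u$. Their total probability is $\err(u)$, where $\err(u)$ denotes any quantity bounded by $C_Me^{-c_Mun}$.

A unit is \emph{slow} if $f_k>\delta$, and \emph{clean} if $f_k\le\theta$. By Lemma \ref{l:junction}, adjacent non-slow units have $\can\le C\delta u$, and adjacent clean units have $\can\le C\theta u$. By \eqref{e:ap}, for small $\delta$, any string of non-slow units has $f\le\delta_1$. Any string of clean units has $f\le C_3\theta$.

Let $\varphi$ be a smooth function on $[0,A+2]$ such that
\[
\kappa t\le\varphi(t)\le1,\qquad\varphi(t)=\kappa t\ \text{ for }t\le\delta/4,\qquad\varphi(t)=1\ \text{ for }t\ge\delta/2 .
\]
Put $\Phi(u)=\E\varphi(f([0,u]))$, so that $\Phi(u)\asymp e(u)$. We will estimate
\[
\Delta=\varphi(f(I))-\overline{\varphi(f_k)} .
\]

Let $Z$ be the sum of $w_k\min(1,f_l/\theta)$ over all pairs $(k,l)$ such that $|k-l|\ge C_0$ and no unit strictly between $I_k\cup I_{k+1}$ and $I_l$ is slow. Both factors are Lipschitz functions, with constants $e^{Cu\Lambda}$, of the points at the ends of the intervening string. So for large $C_0$, Proposition \ref{p:bridge} gives
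\begin{equation}\label{e:Z}
\E Z\le C_Mw(u)e(u)+\err(u).
\end{equation}

\emph{Step 3: no unit is slow.} By \eqref{e:ap} and Taylor's formula,
\[
\Delta\le C_M\sum w_k+\err(u).
\]
If two non-clean units are more than $2C_0+2$ apart, then $\sum w_k\le Z$. Otherwise $f(I)\le C_3\theta+C/M\le\delta/4$. In that case $\varphi(f(I))=\kappa f(I)$, and $\Delta\le\bar w+\err(u)$.

\emph{Step 4: some unit is slow.} If $Z\ge(\delta/2M)^2$, then $\Delta\le C_MZ$. So assume that $Z<(\delta/2M)^2$.

Consider a maximal string of non-slow units that has more than $4C_0$ units and contains a unit with $f_k<\delta/2$. Between that unit and an adjacent slow unit there is an index $k$ with $w_k\ge(\delta/2M)^2$. Since $Z$ is small, every non-clean unit in the string or adjacent to it lies within $C_0$ of this index. So the string has a slow neighbor at only one end. It therefore reaches an end of $I$, and it is clean except for the $3C_0$ units next to the slow neighbor.

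Thus $I=R_-\cup J\cup R_+$. The \emph{rays} $R_\pm$ are strings of clean units, possibly empty. Every unit of $J$ with $f_k<\delta/2$ lies within $4C_0$ of a slow unit, and hence within $4C_0$ of an index with $w_k\ge c$. If a ray is nonempty, then also $\sum w_k\ge c$. With $p=|J|/|I|$ we obtain
\begin{equation}\label{e:low}
\overline{\varphi(f_k)}\ge p-C\bar w+\frac\kappa M\sum_{\text{rays}}f_k .
\end{equation}

Adding $J$ to a ray raises its deficit by at most $C|J|$. Apply Lemma \ref{l:junction} to $R_-$ and $J\cup R_+$, with $N$ a large fixed multiple of $|J|$. Its hypothesis follows from \eqref{e:ap} when $\theta$ is small. If one of the two intervals is shorter than $N$, the bound $\can\le CN$ is trivial. Hence
\[
f(I)\le\frac1M\sum_{\text{rays}}f_k+\bar w+C_4p+\err(u),\qquad f(I)\le C_3\theta+C_4p,
\]
where $C_4$ depends only on $A$ and $\delta_2$.

Take $\kappa\le\min(1/C_4,1/(A+2))$ and $\varpi=\delta/(8C_4)$. If $p\le\varpi$, then $f(I)\le\delta/4$, and \eqref{e:low} gives $\Delta\le C\bar w+\err(u)$. If $p>\varpi$, then \eqref{e:low} gives $\Delta\le1-p+C\bar w$.

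Let $\Gamma=1-p$ in this last case, and $\Gamma=0$ in all other cases. We have shown that, off the discarded events,
\begin{equation}\label{e:step}
\Delta\le\Gamma+C\bar w+C_MZ+\err(u).
\end{equation}

\emph{Step 5: two bounds for $\Gamma$.} By \eqref{e:low}, $\Gamma\le C\big(\overline{\varphi(f_k)}+\bar w\big)$.

For the second bound, suppose that $\Gamma>0$ and that $R_+$ has length in $[s',2s')$, where $s'$ is a power of two. Let $s$ be the largest power of two not exceeding $\varpi s'/4$. If $s<10C_0u$, this ray contributes at most $C/M\le C\bar w$ to $\Gamma$.

Otherwise, cut intervals of length $s$ from the right end of $I$. The first lies in $R_+$ and has $f\le C_3\theta$. One of the first $C$ lies in $J$ and has $f\ge\delta/(40C_0)$. If $\theta$ is small, two adjacent intervals among these have weight at least $c$. This has probability at most $Cw(s)$.

The same argument applies to $R_-$. Therefore
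\[
\E\Gamma\le Cw(u)+C\sum_{u\le s\le Mu}\frac s{Mu}\,w(s).
\]
Inserting the two bounds and \eqref{e:Z} into \eqref{e:step} gives
\begin{align}
\Phi(Mu)&\le C\Phi(u)+Cw(u)+C_Mw(u)e(u)+\err(u),\label{e:one}\\
\Phi(Mu)&\le\Phi(u)+Cw(u)+C\sum_{u\le s\le Mu}\frac s{Mu}w(s)+C_Mw(u)e(u)+\err(u).\label{e:two}
\end{align}

\emph{Step 6: summation.} Fix a large $M$. Then fix $\eps$, small in terms of $M$, and $u_*$, large in terms of $\eps$. Suppose that $U$ is the first power of two with $e(U)\ge\eps$. For large $n$ we have $U>Mu_*$.

By \eqref{e:double}, $e(4U)\le C\eps$. By \eqref{e:w} and \eqref{e:one} at $u=2U$, we get $e(2MU)\le C\eps$. So \eqref{e:w} gives $\sum_{u\le MU}w(u)\le C\eps$.

For each power of two $u_0\in[u_*,Mu_*)$, sum \eqref{e:two} along $u_0,Mu_0,M^2u_0,\dots$, until the scale is at least $U$. Then average over the $\log_2M$ choices of $u_0$. Each $u$ occurs for only one choice, so
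\[
\kappa\eps\le o(1)+\frac{C\eps}{\log_2M}+C_M\eps^2 .
\]
This is false when $M$ is large, $\eps$ is small and $n$ is large. Hence $\sup_ue(u)\le\eps$ for all large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}, (1)--(4)}

By the definition of the deficit,
\[
\big|d([0,u])/u-1\big|\le(A+1)f([0,u]).
\]
On the fiber over the residue $0$, the ratio $d([0,u])/u$ converges almost everywhere to $\chi/(3\Lambda)$. Here $\chi$ is the upper exponent of the composition of the three blocks. So Proposition \ref{p:scales} and Fatou's lemma give
\[
\int|\chi/(3\Lambda)-1|\,dm\to0
\]
for typical words. By Proposition \ref{p:exp}(2) and L\'evy's theorem, $3\Lambda$ is typically $\ell+o(1)$ times the logarithm of the denominator associated with the whole word. This proves (1).

Statement (2) follows from (1) and Pesin's entropy formula \cite{Pe}. Statement (3) follows from (1), applied with $\ell\eps$ in place of $\eps$. Finally, the restriction of $m$ to the stochastic sea is an invariant measure with nonzero exponents. By Katok's closing lemma \cite{Ka}, its support lies in the closure of the hyperbolic periodic points. This proves (4).\qed

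\begin{thebibliography}{99}
\bibitem{BB} J. Bahnm\"uller and T. Bogensch\"utz, \emph{A Margulis--Ruelle inequality for random dynamical systems}, Arch. Math. 64 (1995).
\bibitem{Be} P. Berger, \emph{Coexistence of chaotic and elliptic behaviors among analytic, symplectic diffeomorphisms of any surface}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).
\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).
\bibitem{BRH} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).
\bibitem{Br} R. Brown, \emph{Anosov mapping class actions on the $\mathrm{SU}(2)$-representation variety of a punctured torus}, Ergodic Theory Dynam. Systems 18 (1998).
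\bibitem{CDM} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Dynamics on Markov surfaces: classification of stationary measures}, arXiv:2404.01721.
\bibitem{Ch} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, preprint (2020).
\bibitem{Du} P. Duarte, \emph{Plenty of elliptic islands for the standard family of area preserving maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994).
\bibitem{Fo} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).
\bibitem{FG} G. Forni and W. Goldman, \emph{Mixing flows on moduli spaces of flat bundles over surfaces}, in Geometry and Physics, vol. II, Oxford Univ. Press, 2018.
\bibitem{FGLM} G. Forni, W. Goldman, S. Lawton and C. Matheus, \emph{Non-ergodicity on $\mathrm{SU}(2)$ and $\mathrm{SU}(3)$ character varieties of the once-punctured torus}, Ann. H. Lebesgue 7 (2024).
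\bibitem{Go} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997).
\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
\bibitem{Gor} A. Gorodetski, \emph{On stochastic sea of the standard map}, Comm. Math. Phys. 309 (2012).
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
\bibitem{KL} Y. Kifer and P.-D. Liu, \emph{Random dynamics}, in Handbook of Dynamical Systems, vol. 1B, Elsevier, 2006.
\bibitem{Ko} M. Kontsevich and A. Zorich, \emph{Lyapunov exponents and Hodge theory}, arXiv:hep-th/9701164.
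\bibitem{OA} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint (September 2026), github.com/openai/math.
\bibitem{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).
\bibitem{Sl} S. Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.
\bibitem{TZ} M. Tsujii and Z. Zhang, \emph{Smooth mixing Anosov flows in dimension three are exponentially mixing}, Ann. of Math. 197 (2023).
\bibitem{Ye} W. Yessen, \emph{Newhouse phenomena in the Fibonacci trace map}, arXiv:1507.07912.
\bibitem{Zu} S. Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. 109 (1979).
\end{thebibliography}

\end{document}
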